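\documentclass[reqno]{amsart}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{mathrsfs}

\theoremstyle{plain}
    \newtheorem{thm}{Theorem}[section]
    \newtheorem{ppn}[thm]{Proposition}
    \newtheorem{lem}[thm]{Lemma}
    \newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
    \newtheorem{rmk}[thm]{Remark}
    \newtheorem{ex}[thm]{Example}

\numberwithin{equation}{section}

\def\C{\mathbb{C}}\def\Q{\mathbb{Q}}\def\R{\mathbb{R}}\def\Z{\mathbb{Z}}
\def\P{\mathbb{P}}\def\A{\mathbb{A}}\def\V{\mathbb{V}}
\def\ol#1{\overline{#1}}\def\wt#1{\widetilde{#1}}
\def\ot{\otimes}\def\o{\omega}\def\pd{\partial}\def\G{\Gamma}
\def\sD{\mathscr{D}}
\def\CH{\mathrm{CH}}\def\NS{\mathrm{NS}}\def\ind{\mathrm{ind}}
\def\Htr{H^{1,1}_{\mathrm{tr}}}
\def\div{\operatorname{div}}\def\Gal{\operatorname{Gal}}\def\Spec{\operatorname{Spec}}

\begin{document}

\title{Mordell--Weil Groups and $K_1$-Regulators of Elliptic Surfaces}
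\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Beilinson's Hodge-$\sD$-conjecture for $K_1$ of every elliptic surface which contains infinitely many rational curves. This includes all elliptic surfaces over the projective line with a section of infinite order, whatever their geometric genus and singular fibers. We also show that the indecomposable part of $K_1$ of such a surface has infinite rank whenever its Picard number is not maximal.
\end{abstract}


\maketitle

\section{Introduction}

Let $Y$ be a smooth projective surface over an algebraically closed field $k\subset\C$. The real Beilinson regulator \cite{beilinson} is a map
$$r\colon \CH^2(Y,1)\ot\R \to H^3_\sD(Y_\C,\R(2))\simeq H^{1,1}(Y,\R(1)).$$
Products of divisors and constants, called decomposable cycles, account for the N\'eron--Severi part of the target. The Hodge-$\sD$-conjecture (see \cite{jannsen}) asserts that $r$ is surjective. For $k=\ol\Q$ it is a consequence of Beilinson's conjectures on $L$-values, and it is open. For $k=\C$ it fails for very general surfaces of degree at least $5$ in $\P^3$ \cite{muller-stach} and for very general products of curves of genera $g_1$, $g_2$ with $g_1g_2\ge2$ \cite{chen-lewis-nl}. One would thus like to know which surfaces satisfy it.

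Beilinson treated products of modular curves. Chen--Lewis \cite{chen-lewis} proved the conjecture for $K3$ and abelian surfaces which are general in their moduli, by degeneration. If the geometric genus is large and no modular structure is available, it is already difficult to find enough cycles.

In this paper, we settle the conjecture for a class of surfaces of arbitrary geometric genus. No genericity is assumed.

\begin{thm}[Surjectivity, see Theorem \ref{thm 1}]\label{intro 1}
Let $Y$ be an elliptic surface over $k$ which contains infinitely many rational curves. Then $r$ is surjective.
\end{thm}

The hypothesis holds for every elliptic surface over $\P^1$ with a section of infinite order. For $k=\C$ it cannot be dropped, even over the base $\P^1$ (Remark \ref{sharp}). As a consequence, the conjecture holds for the product of a hyperelliptic curve and any elliptic curve which it covers (Corollary \ref{product}).

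Let $\CH^2(Y,1)_\ind$ denote the quotient of $\CH^2(Y,1)$ by the decomposable cycles, and let $\rho(Y)$ be the Picard number. Theorem \ref{intro 1} gives the lower bound $h^{1,1}(Y)-\rho(Y)$ for the rank of this group. Much more is true, even over $\ol\Q$.

\begin{thm}[Infinite rank, see Theorem \ref{thm 2}]\label{intro 2}
Let $Y$ be as in Theorem \ref{intro 1}, and suppose that $\rho(Y)<h^{1,1}(Y)$. Then $\CH^2(Y,1)_\ind$ has infinite rank.
\end{thm}

Infinite rank was shown by Mildenhall \cite{mildenhall} for squares of modular elliptic curves, using reduction modulo primes. It was shown by Collino \cite{collino} for very general Jacobians of genus two, using variation in moduli. For elliptic surfaces, Asakura \cite{asakura} and Chen--Doran--Kerr--Lewis \cite{cdkl} studied the regulators of cycles supported on singular fibers. Such cycles span a group of finite rank.

Our cycles are instead supported on two sections and two smooth fibers. Let $P$ be a section of infinite order and $O$ the zero section. The parameters $b$ at which $P(b)$ is torsion are dense in $\P^1(\C)$, and each pair $b,b'$ of them gives a cycle $\xi_{b,b'}$. The idea of joining an elliptic curve to rational curves at points which differ by torsion is not new; see \cite{muller-stach}. Our point is to keep the surface fixed and to let $b$ move. For a transcendental $(1,1)$-class $\o$ we have
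$$r(\xi_{b,b'})(\o)=G_\o(b)-G_\o(b')$$
with a smooth function $G_\o$ on the base. Its Laplacian is bilinear in the derivatives of two normal functions, attached to $\o$ and to $P$. This is a curvature formula of the kind familiar from biextensions \cite{hain}. Two further derivatives produce the Manin maps of the two normal functions, and this allows us to decide when $G_\o$ is constant. Theorem \ref{intro 2} follows by combining this with the equidistribution theorem of DeMarco--Mavraki \cite{demarco-mavraki}.

We do not prove the conjecture for all elliptic surfaces over $\ol\Q$: the method says nothing about those with finitely many rational curves. Also, our statements concern one fixed embedding $k\subset\C$.

The paper is organized as follows. Sect.~2 contains the setting and the reduction to fibrations with a section of infinite order. In Sect.~3 we construct the cycles and compute the Laplacian of $G_\o$. In Sect.~4 we study when it vanishes. Theorems \ref{intro 1} and \ref{intro 2} are proved in Sects.~5 and~6.

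\subsection*{Notations}
Throughout, $k$ is an algebraically closed subfield of $\C$. A surface is smooth, projective and connected over $k$, and its cohomology is that of the associated complex manifold. An elliptic surface is not required to have a section. Higher Chow groups are taken with $\Q$-coefficients. We put $dd^c=\frac{i}{\pi}\pd\ol\pd$, so that $dd^c\log|z|$ is the Dirac measure at $0$.

\section{Preliminaries}

\subsection{The regulator}

An element of $\CH^2(Y,1)$ is represented by a finite sum $\xi=\sum_j(C_j,g_j)$. Here $C_j\subset Y$ is an irreducible curve, $g_j\in k(C_j)^\times\ot\Q$, and $\sum_j\div(g_j)=0$ on $Y$. The cycle is decomposable if all the $g_j$ can be taken constant. We identify the target of $r$ with the dual of $H^{1,1}(Y,\R)$. Up to a non-zero constant factor, we then have
\begin{equation}\label{reg}
r(\xi)(\o)=\sum_j\int_{C_j}\log|g_j|\,\o
\end{equation}
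for any closed real $(1,1)$-form $\o$ (see \cite{beilinson}, \cite{jannsen}).

Let $\Htr(Y)$ be the orthogonal complement of $\NS(Y)$ in $H^{1,1}(Y,\R)$. It has dimension $h^{1,1}(Y)-\rho(Y)$, and it is zero if $p_g(Y)=0$. By the Hodge index theorem, the intersection form is negative definite on it. The regulators of the decomposable cycles span the annihilator of $\Htr(Y)$. Hence $r$ is surjective if and only if no non-zero element of $\Htr(Y)$ is annihilated by all the $r(\xi)$.

Let $\lambda\colon Y'\to Y$ be a generically finite morphism of surfaces. The maps $\lambda_*$ and $\lambda^*$ preserve decomposable cycles and the spaces $\Htr$. By the functoriality of the regulator,
\begin{equation}\label{functorial}
r(\lambda_*\xi')(\o)=r(\xi')(\lambda^*\o),\quad r(\lambda^*\xi)(\o')=r(\xi)(\lambda_*\o').
\end{equation}
The map $\lambda^*$ is injective on $\Htr(Y)$. If $\lambda$ is birational, then $\lambda_*$ is injective on $\Htr(Y')$.

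\begin{lem}\label{index}
Suppose that $\o\in\Htr(Y)$ and $\eta\in H^2(Y,\R)$ have the same restriction to a non-empty Zariski open set, and that $\o\cdot\eta=0$. Then $\o=0$.
\end{lem}

\begin{proof}
The class $\o-\eta$ is a real combination of classes of curves, so it is orthogonal to $\o$. Thus $\o^2=\o\cdot\eta=0$, and the Hodge index theorem applies.
\end{proof}

\subsection{The setting}\label{setting}

By a \emph{marked surface} we mean a surface $X$ with $p_g(X)>0$, together with an elliptic fibration $f\colon X\to\P^1$, a zero section $O$ and a section $P$ of infinite order. Let $t$ be the coordinate of $\A^1\subset\P^1$, let $T\subset\A^1$ be the locus over which $f$ is smooth, and put $U=f^{-1}(T)$.

If $f$ is isotrivial with fiber $E$, its monodromy group is a finite group $H$ of automorphisms of $(E,0)$. Let $C\to\P^1$ be the corresponding $H$-cover and $C^\circ$ the inverse image of $T$. Then
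\begin{equation}\label{trivialization}
U\times_TC^\circ\simeq C^\circ\times E,
\end{equation}
and $P$ becomes the graph of an $H$-equivariant morphism $\pi\colon C\to E$. We have $H\ne1$, because $p_g(X)>0$. The fixed points of $H$ on $E$ are torsion, so $\pi$ is not constant.

\begin{lem}\label{dominated}
Let $Y$ be an elliptic surface with $p_g(Y)>0$ which contains infinitely many rational curves. Then there is a dominant rational map from a marked surface to $Y$.
\end{lem}

\begin{proof}
Only finitely many rational curves lie in fibers. So $Y$ has infinitely many rational multisections, and the base is $\P^1$. Let $J\to\P^1$ be the Jacobian fibration; recall that $p_g(J)=p_g(Y)$ (see \cite[Chapter V]{cossec-dolgachev}).

We claim that only finitely many torsion multisections of $J$ are rational. If $J$ is not isotrivial, a multisection of exact order $N$ dominates the modular curve $X_1(N)$, which has positive genus for $N\ge13$. If $J$ is isotrivial, it is birational to a quotient $(C\times E)/H$ as above, and $C$ has positive genus since $p_g(J)>0$. The torsion multisections are the images of curves $C\times\{e\}$. For all but finitely many $e$ the stabilizer in $H$ is trivial, and then the image is birational to $C$. This proves the claim.

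Fix a multisection $D$ of $Y$, of degree $d$. The map $Y\dashrightarrow J$, $y\mapsto dy-D$, is finite on the generic fiber. By the claim, some rational multisection $R$ of $Y$ has non-torsion image. Let $X$ be a desingularization of the base change of $Y$ to the normalization of $R$. Then $R$ gives a section $O$ of $X$, and the divisor $dO-D$ defines a section of infinite order. Finally $p_g(X)\ge p_g(Y)>0$.
\end{proof}

\subsection{Normal functions}

Let $X$ be a marked surface. Let $\wt T$ be the universal cover of $T(\C)$, and $\V$ the local system with fibers $H_1(X_t,\Z)$. A positively oriented basis of $\V$ over $\wt T$ gives a holomorphic map $\tau$ from $\wt T$ to the upper half plane and an isomorphism
$$U\times_T\wt T\simeq(\wt T\times\C)/(\Z+\Z\tau).$$
We write the fiber coordinate as $z=x+\tau y$ with $x,y$ real. The fundamental group $\Pi$ of $T(\C)$ acts on $(x,y)$ through $\mathrm{SL}_2(\Z)$.

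We regard a holomorphic function $u$ on $\wt T$ as a section of the relative Lie algebra, and let $\Pi$ act accordingly. Write
$$u=x_u+\tau y_u$$
with real functions $x_u,y_u$. Then $(x_u,y_u)$ is a smooth section of $\V_\R$ over $\wt T$. We call $u$ a \emph{real normal function} if, for each $\gamma\in\Pi$, the function $\gamma u-u$ corresponds to a flat section of $\V_\R$. In this case the cocycle $\gamma\mapsto\gamma u-u$ defines a class $[u]\in H^1(\Pi,\V_\R)$.

For any holomorphic $u$, the form
$$Du:=dx_u+\tau\,dy_u=du-y_u\,d\tau$$
is of type $(1,0)$. Expanding the left side gives
\begin{equation}\label{mixed}
Du\wedge\ol{Dw}+Dw\wedge\ol{Du}=(\ol\tau-\tau)(dx_u\wedge dy_w+dx_w\wedge dy_u).
\end{equation}

Fix a holomorphic lift $v\colon\wt T\to\C$ of $P$. It is a real normal function. We call $b\in T(\C)$ a \emph{torsion parameter} if $P(b)$ has finite order in $X_b$. The following facts are well known.

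\begin{lem}\label{dense}\
\begin{enumerate}
\item The function $v$ is not of the form $a_0+a_1\tau$ with $a_0,a_1\in\C$.
\item The torsion parameters lie in $T(k)$ and are dense in $T(\C)$.
\end{enumerate}
\end{lem}

\begin{proof}
If $\tau$ is not constant, (1) is Manin's theorem of the kernel \cite{manin}: a section whose logarithm satisfies the Picard--Fuchs equation is torsion. If $\tau$ is constant, (1) says that $\pi$ is not constant.

The solutions of $NP(b)=O(b)$ form a finite set defined over $k$. By (1), $x_v$ and $y_v$ are not both constant, so the real analytic form $Dv$ is non-zero on a dense open set. By \eqref{mixed}, the map $(x_v,y_v)$ is a local diffeomorphism there. The inverse image of $\Q^2$ is therefore dense.
\end{proof}

\section{Regulators}

In this section $X$ is a marked surface. We construct cycles on $X$ and compute how their regulators depend on the torsion parameters.

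\subsection{The cycles}

For a torsion parameter $b$, choose $g_b\in k(X_b)^\times\ot\Q$ with divisor $P(b)-O(b)$. For two torsion parameters $b,b'$, put $h=(t-b)/(t-b')$ and
$$\xi_{b,b'}=(X_b,g_b)-(X_{b'},g_{b'})-(P,h)+(O,h).$$
The divisors of the four terms add up to zero, so $\xi_{b,b'}\in\CH^2(X,1)$. Its class in $\CH^2(X,1)_\ind$ does not depend on the choice of $g_b$ and $g_{b'}$.

Let $\o$ be a smooth closed real $(1,1)$-form whose class lies in $\Htr(X)$. Its integral over each fiber is zero. Hence there is a unique real function $\varphi$ on $U$ such that
$$dd^c(\varphi|_{X_t})=\o|_{X_t},\quad \varphi(O(t))=0\qquad(t\in T(\C)).$$
It is smooth, since the Green operators of the fibers depend smoothly on $t$. Put
$$G_\o(b)=\varphi(P(b))-\int_{\P^1}\log|t-b|\,(P^*\o-O^*\o)\qquad(b\in T(\C)).$$
This is a smooth function on all of $T(\C)$.

\begin{ppn}\label{interpolation}
For all torsion parameters $b,b'$, we have
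$$r(\xi_{b,b'})(\o)=G_\o(b)-G_\o(b').$$
\end{ppn}

\begin{proof}
By the Poincar\'e--Lelong formula,
$$\int_{X_b}\log|g_b|\,\o=\int_{X_b}\log|g_b|\,dd^c\varphi=\varphi(P(b))-\varphi(O(b))=\varphi(P(b)).$$
Now apply \eqref{reg}.
\end{proof}

By Lemma \ref{dense}, it follows that $G_\o$ depends only on the class of $\o$, up to an additive constant.

\subsection{The normal function of a $(1,1)$-class}

Put $\o_0=\o|_U-dd^c\varphi$ and $\beta=O^*\o_0$. The form $\o_0$ is closed, real and of type $(1,1)$, and it restricts to zero on every fiber.

\begin{ppn}\label{normal function}
There is a real normal function $u$ such that, over $\wt T$,
\begin{equation}\label{omega0}
\o_0=dx_u\wedge dy-dy_u\wedge dx+f^*\beta.
\end{equation}
If $[u]=0$, then the class of $\o$ is zero.
\end{ppn}

\begin{proof}
The forms $dt$ and $\theta=dx+\tau\,dy=dz-y\,d\tau$ are a frame for the $(1,0)$-forms on $U\times_T\wt T$. Since $\o_0$ vanishes on the fibers, we can write
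$$\o_0=a\,dt\wedge\ol\theta+\ol a\,d\ol t\wedge\theta+ic\,dt\wedge d\ol t$$
with smooth functions $a$ and $c$, where $c$ is real. The coefficient of $dt\wedge dx\wedge dy$ in $d\o_0=0$ shows that $a\ol\theta$ is closed on each fiber. Thus $a$ is antiholomorphic on the fibers, and so it is a function on $\wt T$. We obtain
$$\o_0=\alpha_1\wedge dx+\alpha_2\wedge dy+ic\,dt\wedge d\ol t,$$
where $\alpha_1=a\,dt+\ol a\,d\ol t$ and $\alpha_2=a\ol\tau\,dt+\ol a\tau\,d\ol t$ are real forms on $\wt T$.

The remaining components of $d\o_0=0$ are
$$d\alpha_1+i\frac{\pd c}{\pd x}\,dt\wedge d\ol t=0,\quad d\alpha_2+i\frac{\pd c}{\pd y}\,dt\wedge d\ol t=0.$$
Averaging over the fibers gives $d\alpha_1=d\alpha_2=0$. Hence $c$ is constant on the fibers, and $ic\,dt\wedge d\ol t=f^*\beta$. Choose real functions $x_u,y_u$ on $\wt T$ with $dx_u=\alpha_2$ and $dy_u=-\alpha_1$, and put $u=x_u+\tau y_u$. Then \eqref{omega0} holds. Moreover
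$$du=\alpha_2-\tau\alpha_1+y_u\,d\tau=a(\ol\tau-\tau)\,dt+y_u\,d\tau$$
is of type $(1,0)$, so $u$ is holomorphic.

The form $\o_0-f^*\beta$ is $\Pi$-invariant, and it is the determinant pairing of $(dx_u,dy_u)$ with $(dx,dy)$. Hence $(dx_u,dy_u)$ is a $\Pi$-invariant form with values in $\V_\R$. This means that $u$ is a real normal function.

Suppose that $[u]=0$. After changing the constants of integration, $(x_u,y_u)$ is $\Pi$-invariant. Then $x_u\,dy-y_u\,dx$ is a form on $U$, and its differential is $\o_0-f^*\beta$. The form $\beta$ is exact because $T(\C)$ is not compact. So $\o|_U$ is exact, and Lemma \ref{index} with $\eta=0$ concludes the proof.
\end{proof}

\subsection{Regulator formula}

\begin{thm}\label{laplacian}
Let $u$ be as in Proposition \ref{normal function}, and let $v$ be the lift of $P$. Then
$$dd^cG_\o=\frac{Du\wedge\ol{Dv}+Dv\wedge\ol{Du}}{\tau-\ol\tau}.$$
\end{thm}

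\begin{proof}
Since $O^*\varphi=0$, the definition of $G_\o$ gives
$$dd^cG_\o=P^*dd^c\varphi-P^*\o+O^*\o=-P^*\o_0+\beta.$$
Along $P$ we have $(x,y)=(x_v,y_v)$. By \eqref{omega0}, the right side equals
$$-(dx_u\wedge dy_v+dx_v\wedge dy_u).$$
The assertion follows from \eqref{mixed}.
\end{proof}

\section{Non-vanishing}

In this section we show that the functions $G_\o$ detect all transcendental classes.

\subsection{A differential identity}

\begin{lem}\label{proportional}
If $G_\o$ is constant, then $u=icv+a_0+a_1\tau$ for some $c\in\R$ and $a_0,a_1\in\C$.
\end{lem}

\begin{proof}
Suppose first that $\tau$ is constant. Then $Du=du$ and $Dv=dv\ne0$. By Theorem \ref{laplacian}, the meromorphic function $du/dv$ is purely imaginary, hence constant.

Now suppose that $\tau$ is not constant. By analytic continuation, we may work on a small disc on which $\tau$ is a coordinate. Write $\pd$, $\ol\pd$ for $\pd/\pd\tau$, $\pd/\pd\ol\tau$, and use primes for derivatives of holomorphic functions. Put
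$$\delta=\tau-\ol\tau,\quad A=u'-y_u,\quad B=v'-y_v,\quad M=A\ol B+\ol AB.$$
Then $Du=A\,d\tau$ and $Dv=B\,d\tau$, so Theorem \ref{laplacian} gives $M=0$.

From $y_u=(u-\ol u)/\delta$ we get $\pd y_u=A/\delta$ and $\ol\pd y_u=-\ol A/\delta$. Therefore
$$\pd(\delta A)=\delta u'',\quad \pd\ol A=-A/\delta,\quad \ol\pd A=\ol A/\delta,\quad \ol\pd(\delta\ol A)=\delta\,\ol{u''},$$
and the same holds for $B$ and $v$. It follows that
\begin{align*}
\pd(\delta M)&=\delta\,(u''\ol B+v''\ol A)-2AB,\\
\ol\pd\pd(\delta M)&=\delta\,(u''\ol{v''}+v''\ol{u''})-2M/\delta.
\end{align*}
Since $M=0$, we obtain $u''\ol{v''}+v''\ol{u''}=0$. By Lemma \ref{dense} (1), $v''$ is not identically zero. Hence $u''/v''$ is a purely imaginary constant, and the lemma follows by integration.
\end{proof}

\begin{ppn}\label{constant}
Let $X$ be a marked surface, let $\o\in\Htr(X)$, and suppose that $G_\o$ is constant.
\begin{enumerate}
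\item If $f$ is not isotrivial, then $\o=0$.
\item If $f$ is isotrivial, then the pull-back of $\o$ to $C^\circ\times E$ by \eqref{trivialization} is the restriction of $(\pi\times\mathrm{id})^*\eta$ for some $\eta\in H^2(E\times E,\R)$.
\end{enumerate}
\end{ppn}

\begin{proof}
(1) The map $(a_0,a_1)\mapsto a_0+a_1\tau$, from flat sections of $\V_\C$ to holomorphic functions on $\wt T$, is $\Pi$-equivariant. It is injective because $\tau$ is not constant. Hence Lemma \ref{proportional} gives $[u]=ic[v]$ in $H^1(\Pi,\V_\C)$. Both $[u]$ and $[v]$ are real, so $[u]=0$. Proposition \ref{normal function} gives $\o=0$.

(2) Here $du=ic\,dv$, so $dx_u$ and $dy_u$ are linear combinations of $dx_v$ and $dy_v$ with constant real coefficients. The latter are the pull-backs by $\pi$ of invariant forms on $E$. The assertion follows from \eqref{omega0}, since $\beta$ is exact.
\end{proof}

\subsection{The isotrivial case}

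The classes left over in (2) are detected by another fibration. Write $E$ as $y^2=q(x)$ with a cubic polynomial $q$, and let $S$ be the Kummer surface of $E\times E$.

\begin{lem}\label{kummer}
If $j(E)\ne0$, then $S$ is a marked surface with a non-isotrivial fibration.
\end{lem}

\begin{proof}
We have $p_g(S)=1$. With $t=y_2/y_1$, the surface $S$ is birational to $t^2q(x_1)=q(x_2)$. This is the base change by $s=t^2$ of the rational elliptic surface given by the pencil of cubics $s\,q(x_1)=q(x_2)$. It suffices to show that the latter surface is non-isotrivial and has positive Mordell--Weil rank.

The pencil has nine distinct base points. The members $s=0$ and $s=\infty$ consist of three lines each. Since $j(E)\ne0$, the polynomial $q'$ has two distinct zeros $c_1,c_2$. The singular points of the remaining members are exactly the four points $(c_i,c_j)$, and they are ordinary nodes. So there is a multiplicative fiber, and the fibration is not isotrivial.

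A nodal cubic with $m\ge2$ components has at least $m$ nodes. If $m_s$ denotes the number of components of the fiber over $s$, we get $\sum_s(m_s-1)\le2+2+3$. By the Shioda--Tate formula \cite{shioda}, the rank is $8-\sum_s(m_s-1)\ge1$.
\end{proof}

The quotient map $E\times E\dashrightarrow S$ becomes a morphism after blowing up the sixteen $2$-torsion points. Pull-back followed by push-forward gives a map
\begin{equation}\label{to kummer}
\Htr(E\times E)\to\Htr(S).
\end{equation}
It is injective, since $-1$ acts trivially on $H^2(E\times E)$.

\subsection{Dominated surfaces}\label{diagram}

Let $Y$ be a surface which is rationally dominated by a marked surface $X$. We define one or two marked surfaces $X_j$, together with maps
$$\G_j^*\colon\Htr(Y)\to\Htr(X_j).$$

Put $X_1=X$. Choose a birational morphism $\varepsilon\colon Z\to X$ and a generically finite morphism $\lambda\colon Z\to Y$, and put $\G_1^*=\varepsilon_*\lambda^*$. This map is injective.

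If $X$ is isotrivial, choose a birational morphism $Z'\to C\times E$, which is an isomorphism over $C^\circ\times E$, such that \eqref{trivialization} induces a morphism $\lambda'\colon Z'\to X$. Let $\kappa\colon Z'\to E\times E$ be induced by $\pi\times\mathrm{id}$. If moreover $j(E)\ne0$, let $X_2$ be the marked surface $S$ of Lemma \ref{kummer}, and let $\G_2^*$ be the composite of $\kappa_*\lambda'^*\G_1^*$ with \eqref{to kummer}. In the other cases there is no $X_2$.

Let $\G_{j*}\colon\CH^2(X_j,1)\to\CH^2(Y,1)$ be the transposed composite of pull-backs and push-forwards. For $\o\in\Htr(Y)$, write $G_{j,\o}$ for the function attached to $X_j$ and $\G_j^*\o$. By \eqref{functorial} and Proposition \ref{interpolation},
\begin{equation}\label{on Y}
r(\G_{j*}\xi_{b,b'})(\o)=G_{j,\o}(b)-G_{j,\o}(b')
\end{equation}
for all torsion parameters $b,b'$ of $X_j$.

\begin{ppn}\label{key}
If $\o\in\Htr(Y)$ is non-zero, then one of the functions $G_{j,\o}$ is not constant.
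\end{ppn}

\begin{proof}
Suppose that they are all constant. It suffices to show that $\o_1=\G_1^*\o$ is zero. If $X$ is not isotrivial, this is Proposition \ref{constant} (1).

Otherwise put $\o_2=\kappa_*\lambda'^*\o_1\in\Htr(E\times E)$. If $j(E)=0$, then $E\times E$ has Picard number $4$, so $\o_2=0$. If $j(E)\ne0$, then $\G_2^*\o=0$ by Proposition \ref{constant} (1) applied to $S$, and again $\o_2=0$ because \eqref{to kummer} is injective.

By Proposition \ref{constant} (2), the class $\lambda'^*\o_1\in\Htr(Z')$ agrees on $C^\circ\times E$ with some $\kappa^*\eta$. We have $\lambda'^*\o_1\cdot\kappa^*\eta=\o_2\cdot\eta=0$. Lemma \ref{index} gives $\lambda'^*\o_1=0$, and so $\o_1=0$.
\end{proof}

\section{Surjectivity}

Theorem \ref{intro 1} is trivial if $p_g(Y)=0$. Otherwise, by Lemma \ref{dominated}, it is a special case of the following.

\begin{thm}\label{thm 1}
Let $Y$ be a surface which is rationally dominated by a marked surface. Then
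$$r\colon\CH^2(Y,1)\ot\R\to H^3_\sD(Y_\C,\R(2))$$
is surjective. More precisely, the target is spanned by the regulators of the decomposable cycles and of the cycles $\G_{j*}\xi_{b,b'}$.
\end{thm}

\begin{proof}
Suppose that $\o\in\Htr(Y)$ is annihilated by all the $r(\G_{j*}\xi_{b,b'})$. By \eqref{on Y}, each $G_{j,\o}$ is constant on the set of torsion parameters. This set is dense, so $G_{j,\o}$ is constant. Proposition \ref{key} gives $\o=0$.
\end{proof}

\begin{cor}\label{product}
Let $C$ be a hyperelliptic curve with a non-constant morphism to an elliptic curve $E$. Then $r$ is surjective for $C\times E$.
\end{cor}

\begin{proof}
Let $\iota$ be the hyperelliptic involution and $\pi\colon C\to E$ the morphism. The map $\pi+\pi\iota$ factors through $\P^1$, so it is constant. After a translation we may assume that $\pi\iota=-\pi$. Then $\pi$ defines a section of infinite order of the elliptic surface $X\to\P^1$ obtained by resolving $(C\times E)/(\iota,-1)$. So $r$ is surjective for $X$.

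The space $\Htr(C\times E)$ lies in $H^1(C)\ot H^1(E)$, on which $(\iota,-1)$ acts trivially. Hence it injects into $\Htr(X)$, as in \eqref{to kummer}. The corollary follows from \eqref{functorial}.
\end{proof}

\begin{rmk}\label{sharp}
Let $C$ be a very general curve of genus two and $E$ a very general elliptic curve. Then $r$ is not surjective for $C\times E$ \cite{chen-lewis-nl}. By the proof above, it is not surjective for the elliptic surface over $\P^1$ which resolves $(C\times E)/(\iota,-1)$. So Theorem \ref{intro 1} is false over $\C$ without the hypothesis on rational curves.
\end{rmk}

\begin{ex}
Take an elliptic curve $y^2=x^3+a(t)x+b(t)$ with $a,b\in k[t]$. Take $x_0\in k[t]$ such that $d=x_0^3+ax_0+b$ has a simple zero at a point where the discriminant does not vanish. The twist
$$d(t)\,y^2=x^3+a(t)x+b(t)$$
has a fiber of type $I_0^*$ there, so its torsion sections are killed by $2$. Hence the section $(x_0,1)$ has infinite order, and $r$ is surjective. For general $x_0$, the geometric genus grows linearly with $\deg x_0$, while the number of multiplicative fibers stays bounded.
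\end{ex}

\section{Infinite Rank}

\subsection{Equidistribution}

We use the following result of DeMarco--Mavraki \cite[Theorem 1.1, Corollary 1.2]{demarco-mavraki}. For the description of the limit measure, see also \cite{cdmz}.

Let $(X,f,O,P)$ be an elliptic surface over a number field $F\subset\C$, with a section $P$ of non-zero canonical height. Let $b_1,b_2,\dots$ be distinct torsion parameters. Then the uniform probability measures on the orbits $\Gal(\ol\Q/F)\cdot b_n$ converge weakly. On $T(\C)$, the limit is a positive multiple of $|dx_v\wedge dy_v|$.

On a marked surface, $P$ has non-zero canonical height. By the proof of Lemma \ref{dense}, the limit measure gives positive mass to every non-empty open set.

\begin{lem}\label{orbit}
Let $X$ be a marked surface defined over a number field $F$. A continuous function $G\colon T(\C)\to\R$ which is constant on the $\Gal(\ol\Q/F)$-orbit of every torsion parameter is constant.
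\end{lem}

\begin{proof}
Otherwise there are non-empty open sets $W_1,W_2$ with $G(W_1)\cap G(W_2)=\emptyset$. For large $n$, the orbit of $b_n$ meets both, which is a contradiction.
\end{proof}

\subsection{The rank}

If $\rho(Y)<h^{1,1}(Y)$, then $p_g(Y)>0$. So Theorem \ref{intro 2} follows from Lemma \ref{dominated} and the next result.

\begin{thm}\label{thm 2}
Let $Y$ be a surface which is rationally dominated by a marked surface, and suppose that $\rho(Y)<h^{1,1}(Y)$. Then the cycles $\G_{j*}\xi_{b,b'}$ span an infinite-dimensional subspace of $\CH^2(Y,1)_\ind$.
\end{thm}

\begin{proof}
First let $k=\ol\Q$, and suppose that the span is finite-dimensional. Choose a number field $F$ over which the following are defined: the surfaces, sections and morphisms of Sect.~\ref{diagram}, finitely many cycles generating the span, and one torsion parameter $b_0$ for each $X_j$. Then $\Gal(\ol\Q/F)$ acts trivially on the span. For $\sigma$ in this group, we have $\sigma\xi_{b,b_0}=\xi_{\sigma b,b_0}$ modulo decomposable cycles. Hence
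$$\G_{j*}\xi_{\sigma b,b_0}=\G_{j*}\xi_{b,b_0}\quad\text{in }\CH^2(Y,1)_\ind.$$
Take a non-zero $\o\in\Htr(Y)$. By \eqref{on Y}, we have $G_{j,\o}(\sigma b)=G_{j,\o}(b)$ for all $j$, $b$ and $\sigma$. By Lemma \ref{orbit}, every $G_{j,\o}$ is constant. This contradicts Proposition \ref{key}.

We deduce the general case by specialization. The cycles are defined over $k$, so it suffices to treat $k=\C$. The data of Sect.~\ref{diagram} are defined over a finitely generated extension $K$ of $\ol\Q$. Spread them out over a smooth $\ol\Q$-variety $B$ with function field $K$.

After shrinking $B$, all the surfaces are smooth and projective over $B$, and the fiber at each closed point is again a set of data as in Sect.~\ref{diagram}. Indeed, non-isotriviality and $j(E)\ne0$ are open conditions. The sections remain of infinite order, because by Shioda's formula \cite{shioda} their heights are constant on a dense open set. By \cite{andre} or \cite[Theorem 1.1]{maulik-poonen}, there is a point $s\in B(\ol\Q)$ with $\rho(Y_s)=\rho(Y)$. The first case therefore applies to $Y_s$.

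Put $R_e=\ol\Q[[\epsilon^{1/e}]]$ for $e\ge1$. Choose a morphism $\Spec R_1\to B$ which sends the closed point to $s$ and the generic point to the generic point. An algebraic closure of the fraction field of $R_1$ is isomorphic to $\C$ over $K$. We may thus regard our data over $\C$ as the geometric generic fiber of a family over $R_1$.

Every torsion parameter of $X_{j,s}$ lifts to a torsion parameter over some $R_e$. In fact, the equation $NP=O$ defines a divisor on the smooth locus of the base over $R_1$. This divisor does not contain the special fiber, so it is flat over $R_1$. The function $g_b$ lifts to a function with horizontal divisor on the corresponding elliptic curve over $R_e$. Hence each cycle $\G_{j*}\xi_{b,b'}$ on $Y_s$ is the specialization of a cycle of the same form on $Y$.

A linear relation among finitely many of these lifts modulo decomposable cycles holds over the fraction field of some $R_e$. Consider the specialization homomorphism on $\CH^2(-,1)$ attached to the uniformizer $\epsilon^{1/e}$. It sends the product of a divisor and a constant to the product of the specialized divisor and the leading coefficient of the constant. So it preserves decomposable cycles, and the relation persists in $\CH^2(Y_s,1)_\ind$. Consequently, lifts of linearly independent cycles are linearly independent, and the theorem follows.
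\end{proof}

\end{document}
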